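\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}

\begin{document}
\title[Two quadratic equations in many variables]{Hilbert's tenth problem for two quadratic equations in many variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be polynomials of degree at most two with integer coefficients. We give an algorithm which decides whether $f=g=0$ has a solution in integers, assuming only that the quadratic parts of $f$ and $g$ cannot be written in terms of fewer than $31$ linear forms. Thus Hilbert's tenth problem for two quadratic equations reduces to the case of at most $30$ unknowns.
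\end{abstract}

\maketitle

\section{Background and main results}

Let $f$ and $g$ be polynomials of degree at most two with integer coefficients in the variables $x=(x_1,\ldots,x_n)$. We ask for an algorithm which decides whether the system
\begin{equation}\label{sys}
f(x)=g(x)=0
\end{equation}
has a solution $x\in\Z^n$.

For a single quadratic equation such an algorithm was found by Siegel \cite{Si}. Grunewald and Segal gave another in \cite{GS1}, and in \cite{GS2} they extended it to allow congruences and linear inequalities. At the other extreme, every Diophantine equation can be rewritten as a system of quadratic equations, so by the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma} there is no algorithm for arbitrary quadratic systems. The first case left open by these results is that of two equations.

When there are many variables it is natural to turn to the circle method. Let $F$ and $G$ be the quadratic parts of $f$ and $g$. The method of Birch \cite{Bi} and Schmidt \cite{Sch} counts the solutions in a large box if all the forms $aF+bG$ have large rank. Dietmann \cite{Di} and Schindler \cite{Schi} showed that only rational $a,b$ matter, and for systems of forms the number of variables has been reduced by Rydin Myerson \cite{RM} and by Kim and Yeon \cite{KY}, among others. To deduce that a solution exists one also needs a nonsingular real solution of $F=G=0$.

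Neither of these two conditions follows from having many variables, and without them solubility is not governed by congruences. For example, a cubic equation due to Watson (see \cite{DL}) may be written as the pair
\begin{equation}\label{watson}
w=1+x_1^2+\ldots+x_m^2,\qquad (2x_1-1)w+x_1x_2=0.
\end{equation}
For $m\geq5$ it is soluble modulo every integer, and its real solutions are unbounded. It has no integer solution, since $w>|x_1x_2|$.

Let $N(f,g)$ be the least number of linear forms in which both $F$ and $G$ can be written. We call it the number of \emph{essential variables}. To our knowledge no algorithm was known under the sole assumption that this number is large. Our main result provides one.

\begin{thm}\label{main}
There is an algorithm which decides whether \eqref{sys} has an integer solution, for every pair with $N(f,g)\geq31$. It also applies whenever every nontrivial rational linear combination of $F$ and $G$ has rank at least $13$.
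\end{thm}

In the first statement nothing is assumed about singularities, signatures, or the ranks of individual forms. Inessential variables are easily removed, which gives the following.

\begin{cor}\label{reduce}
Hilbert's tenth problem for two quadratic equations in arbitrarily many unknowns is Turing equivalent to the same problem in at most $30$ unknowns.
\end{cor}

We do not settle the remaining pairs, which include curves of genus one; see Section 8. The proof of Theorem \ref{main} needs a description of the values of one quadratic polynomial at the integer zeros of another, and this holds in any number of variables.

\begin{thm}\label{values}
There is an algorithm which, given any $f$ and $g$ as above, decides whether $g$ is bounded above on $\{x\in\Z^n: f(x)=0\}$ and, if it is, lists the nonnegative values that $g$ takes on this set.
\end{thm}

In particular one can decide whether $f(x)=0$, $g(x)\geq0$ has an integer solution. For linear $g$ this decision problem is covered by \cite{GS2}.

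\section{Overview}

We first divide the pairs according to whether some rational combination of $F$ and $G$ has small rank. Separating the forms of small rank from a remainder of large rank is a technique of Schmidt \cite{Sch}; see also the regularization in Cook and Magyar \cite[Section 3]{CM}.

If $F$ has small rank, then $f$ involves only a few variables. We can then split off five variables $y$ so that the system becomes
\[
f(z)=0,\qquad g_0(z)=h(y),
\]
where the quadratic part of $h$ is nondegenerate. If it is indefinite, the values of $h$ are described by congruences. If it is positive definite, this is true only of the large values. So we must know whether $g_0$ is bounded above on the zeros of $f$ in a residue class, and which values it takes if it is. That is the purpose of Theorem \ref{values}.

If all rational combinations have large rank, the circle method applies directly unless some real combination $\la F-G$ is semidefinite. The same configuration is the difficult case of Theorem \ref{values}. The solutions then lie in a convex cylinder or paraboloid around the radical $K$ of $\la F-G$, and the singular integral gives no information. The number $\la$ may be irrational. This happens, for instance, if one writes out the equation $w_1^2+\ldots+w_m^2-\sqrt2\,w_0^2=c$ over $\Z[\sqrt2]$ in coordinates.

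To treat this case we use isometries of $F$ associated with $K$. They also preserve $G$, so they change only the terms of lower degree in $g$. If they make these terms grow, they open up the paraboloid. In the new coordinates we have a pair with the same quadratic parts and with linear coefficients of size $P$, and on a box of side $P$ its singular integral is positive. The circle method then gives a local to global principle. In the other cases either the solutions lie on finitely many rational hyperplanes, as in \eqref{watson}, or each of them can be moved into a bounded region. The use of the integral orthogonal group to move solutions towards a prescribed null direction is due to Grunewald and Segal \cite{GS2}.

\subsection{Outline and Notation}
Section 3 constructs the isometries, and Section 4 treats semidefinite pencils. Theorem \ref{values} is proved in Section 5. Section 6 contains the form of the circle method that we need, and Theorem \ref{main} is proved in Section 7.

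\medskip
\noindent\textbf{Remarks on notation.}
We work with polynomials $f,g$ of degree at most two on a finite dimensional rational vector space $V$. We write $F(x,y)$ for the symmetric bilinear form with $F(x,x)=F(x)$, and $\rad F$ for its radical. Thus $N(f,g)$ is the codimension of $\rad F\cap\rad G$. The symbol $\perp$ refers to $F$, and a vector $v$ is \emph{null} if $F(v)=0$. The directional derivative $\partial_vf$ is an affine function with linear part $2F(v,\cdot)$, and
\[
f(x+tv)=f(x)+t\,\partial_vf(x)+t^2F(v).
\]
A \emph{split plane} is a nondegenerate quadratic space of dimension two which has a nonzero null vector over its field of definition. Over $\R$ we call it a \emph{hyperbolic plane}. In a real nondegenerate indefinite space every nonzero vector lies in a hyperbolic plane.

A \emph{coset} is a translate $\La\subset V$ of a lattice of full rank. We put
\[
X=\{x\in\La: f(x)=0\},\qquad X^+=\{x\in X: g(x)\geq0\}.
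\]
Working with cosets lets us move the origin to any rational point. The values of a rational polynomial on a coset have bounded denominators, so a bounded set of such values is finite. A rational affine subspace meets $\La$ in a coset of that subspace or not at all. If $V=U_1\oplus U_2$, then $\La$ is a finite union of sums $\La_1+\La_2$ of cosets $\La_i\subset U_i$. All these operations are effective.

We use Tarski's decision procedure for the real field without further comment. In particular the bounds for semialgebraic sets in Sections 4 and 5 are computable. We also use the following.

\begin{thmA}[Grunewald and Segal \cite{GS2}]
There is an algorithm which decides whether one quadratic equation, together with finitely many congruences and linear inequalities, all with integer coefficients, has an integer solution.
\end{thmA}

Hence we can decide whether $X$ is empty, and whether a given rational affine function is positive, or nonzero, somewhere on $X$.

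\section{A lemma on isometries}

The isometries in this section come from Pell's equation.

\begin{lemma}\label{pell}
Let $E\subset\R$ be a number field, and let $F$ be a nondegenerate quadratic form on an $E$-space $W$ which is not a split plane. Let $u_0,u_0'\in W\otimes_E\R$ be null vectors with $F(u_0,u_0')\neq0$. Then there are null vectors $u,u'$ arbitrarily close to $u_0,u_0'$, an algebraic unit $\eps>1$, and an isometry $\delta$ of $W$ defined over $E$, such that for all $j\in\Z$
\begin{equation}\label{delta}
\delta^jx=x+(\eps^j-1)\frac{F(x,u')}{F(u,u')}\,u+(\eps^{-j}-1)\frac{F(x,u)}{F(u,u')}\,u'.
\end{equation}
\end{lemma}

\begin{proof}
We first find a plane $\Pi\subset W$, anisotropic over $E$, whose real span is close to that of $u_0,u_0'$. If $\dim W=2$, take $\Pi=W$. Otherwise fix a finite place of $E$. The completion of $W$ contains an anisotropic plane: if it is isotropic, it contains a split plane, which represents every scalar, and a non-null vector orthogonal to this plane. Anisotropy over a local field is an open condition, so weak approximation for a pair of vectors gives $\Pi$.

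The real span of $\Pi$ has null vectors $u,u'$ close to $u_0,u_0'$. Identify $\Pi$ with a quadratic extension $E'$ of $E$, so that $F$ is a multiple of the norm. The inclusion $E\subset\R$ has two real extensions to $E'$, and they are proportional to the coordinates along $u$ and $u'$. By Dirichlet's theorem some unit $\eta$ of $E'$ has different absolute values under them. Let $\delta$ be multiplication by $(\eta/\bar\eta)^{\pm2}$ on $\Pi$, with the appropriate sign, and the identity on $\Pi^\perp$.
\end{proof}

Suppose that all eigenvalues of $\ga\in GL(V)$ are algebraic units. Then $\ga$ is an automorphism of some lattice containing $\La$, and it has finite order modulo every integer. It follows that
\begin{equation}\label{powers}
\ga^{j!}\La=\La\ \text{ for large } j,\qquad \ga^{j!}\to1\ \text{ over } \Q_p \text{ for every prime } p.
\end{equation}

As a first application we extend one case of Theorem A to irrational linear forms.

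\begin{lemma}\label{sign}
Let $f=F-c$, where $F$ is nondegenerate and indefinite and $\dim V\geq3$. Given a nonzero linear form $\varphi$ with real algebraic coefficients, one can decide whether $\varphi$ is positive somewhere on $X$.
\end{lemma}

\begin{proof}
Call $x$ \emph{good for} $\varphi$ if there are real null vectors $u,u'$ with
\begin{equation}\label{good}
F(x,u')\,F(u,u')\,\varphi(u)>0.
\end{equation}
If $\varphi(x)>0$ then $x$ is good, as one sees by writing $x$ in a null basis of a hyperbolic plane containing it. Conversely let $x\in X$ be good. Since \eqref{good} is an open condition, Lemma \ref{pell} and \eqref{powers} give points $\delta^{j!}x\in X$ at which $\varphi$ tends to $+\infty$. So $\varphi$ is positive somewhere on $X$ if and only if $X$ contains a good point.

By Theorem A we may assume that we have found a nonzero $x_0\in X$. We can test whether it is good, so assume that it is not. Put $\psi=F(x_0,\cdot)$. For all null $u,u'$ we have
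\[
\psi(u')F(u,u')\varphi(u)\leq0,\qquad \psi(u)F(u,u')\varphi(u')\leq0.
\]
Multiplying, we find that $\varphi\psi$ cannot have opposite signs at $u$ and $u'$ when $F(u,u')\neq0$. No nonempty open subset of the real null cone lies in a finite union of hyperplanes, so $\varphi\psi$ does not change sign on this cone. Replacing $\psi$ by $-\psi$ if necessary, we have $\varphi\psi\geq0$ there. In \eqref{good} we may perturb $u$ so that $\varphi(u)\psi(u)\neq0$, and hence $\varphi$ and $\psi$ have the same good points. As $\psi$ is rational, Theorem A applies.
\end{proof}

\section{Semidefinite pencils}

Throughout this section we assume that $\rad F\cap\rad G=0$, and that $\la$ is a real algebraic number for which $\la F-G$ is positive semidefinite. Put
\[
E=\Q(\la),\qquad \Phi=\la f-g,\qquad K=\rad(\la F-G)\subset V\otimes E,
\]
and let $K_\R$ be the real span of $K$. There is a linear form $\ell$ on $K$, independent of the choice of origin, such that
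\begin{equation}\label{ell}
\Phi(x+v)=\Phi(x)-\ell(v)\qquad (v\in K_\R).
\end{equation}
On any complement of $K_\R$ the quadratic part of $\Phi$ is positive definite. We have $g=-\Phi$ on $X$, and so $\Phi\leq0$ on $X^+$. For $v\in K_\R$ we have $G(v,\cdot)=\la F(v,\cdot)$, and therefore
\begin{equation}\label{nonzero}
F(v,\cdot)\neq0\qquad (0\neq v\in K_\R).
\end{equation}

For an embedding $\sigma:E\to\C$ let $K^\sigma$ be the radical of $\sigma(\la)F-G$.

\begin{lemma}\label{conj}
The spaces $K^\sigma$ are mutually orthogonal for both $F$ and $G$. If $K\neq0$, then $E$ is totally real and $F$ is definite on $K^\sigma$ for every $\sigma\neq\mathrm{id}$. In particular $F|_K$ is anisotropic over $E$ when $\la$ is irrational.
\end{lemma}

\begin{proof}
For $v\in K^\sigma$ and $w\in K^\tau$ we have $\sigma(\la)F(v,w)=G(v,w)=\tau(\la)F(v,w)$, which gives the orthogonality. Let $\sigma\neq\mathrm{id}$, and let $v\neq0$ lie in the complex span of $K^\sigma$. Then
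\[
(\la F-G)(v,\bar v)=(\la-\sigma(\la))\,F(v,\bar v).
\]
The left side is positive, since otherwise $v$ would also lie in the complex span of $K$, and hence in the common radical. If $\sigma$ were not real, the right side would vanish by orthogonality. So $\sigma$ is real and $F$ is definite on $K^\sigma$.
\end{proof}

Suppose that $F|_K$ is nondegenerate. The sum of the $K^\sigma$ is then direct and is defined over $\Q$. Let $V_1$ be the corresponding subspace of $V$. The decomposition $V=V_1\oplus V_1^\perp$ is orthogonal for both forms. In this situation \emph{we choose the origin so that the linear part of $f$ vanishes on $V_1$}. The linear part $g_1$ of $g$ then restricts to $\ell$ on $K$. An isometry $\delta$ of $K$ defines a rational map $\ga\in GL(V)$, equal to $\delta^\sigma$ on $K^\sigma$ and to the identity on $V_1^\perp$. It satisfies
\begin{equation}\label{action}
f(\ga x)=f(x),\qquad g(\ga x)=g(x)+g_1(\ga x-x).
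\end{equation}

\begin{defin}
The triple $(f,g,\la)$ is of \emph{bounded type} if $\ell=0$ or $F$ is definite on $K_\R$. Otherwise it is of
\begin{itemize}
\item \emph{cuspidal type} if $K$ is a null line or a split plane,
\item \emph{unipotent type} if $F|_K$ is degenerate and $\dim K\geq2$,
\item \emph{hyperbolic type} if $F|_K$ is nondegenerate and $K$ is not a split plane.
\end{itemize}
\end{defin}

These cases are exhaustive and can be told apart effectively. By Lemma \ref{conj}, $\la$ is rational in the cuspidal and unipotent types. Outside the bounded type $K_\R$ contains a nonzero null vector, so $F$ is indefinite by \eqref{nonzero}. The aim of this section is to prove the next three results.

\begin{prop}\label{bounded}
In the bounded type the set $g(X^+)$ is finite and can be computed.
\end{prop}

\begin{prop}\label{cusp}
In the cuspidal type one can compute finitely many rational affine hyperplanes which cover $X^+$. Each of them is parallel to $e^\perp$ for a nonzero $e\in K$ with $K\cap e^\perp=\Q e$.
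\end{prop}

\begin{prop}\label{moving}
In the unipotent and hyperbolic types the following hold.
\begin{enumerate}
\item There are affine maps $\ga_j$ of $V$ with $\ga_j\La\subset\La$ and $f\circ\ga_j=f$, such that $g\circ\ga_j-g$ is an affine function whose coefficients tend to $0$ in every $\Q_p$. Its linear part has real norm $P_j\to\infty$, and its constant term is $O(P_j)$.
\item One can either certify that $g$ is unbounded above on $X$, or compute finitely many rational affine hyperplanes which cover $X^+$.
\end{enumerate}
\end{prop}

Note that statement (1) does not depend on the choice of origin. For the first proposition we need a case of the compactness criterion for arithmetic groups.

\begin{thmB}[\cite{BHC}, \cite{MT}]
Let $\mathbf H$ be the restriction of scalars to $\Q$ of the special orthogonal group of an anisotropic quadratic form over a number field. If $\Gamma$ is an arithmetic subgroup of $\mathbf H$, then $\mathbf H(\R)=C\,\Gamma$ for a compact set $C$.
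\end{thmB}

\begin{proof}[Proof of Proposition \ref{bounded}]
If $F$ is definite on $K_\R$, or $K=0$, then $\la'F-G$ is positive definite for some $\la'$ near $\la$. As $\la'f-g\leq0$ on $X^+$, this set is finite and can be listed.

So let $\ell=0$. If $\la$ is rational, then $\Phi$ is a polynomial on $V/K$ with positive definite quadratic part. Hence $X^+$ lies in finitely many translates of $K$. On each of them $\Phi$ is constant, and Theorem A tells us which of them meet $X$.

It remains to treat irrational $\la$, with $F$ indefinite on $K_\R$. The rational form $g_1$ vanishes on $K$, hence on $V_1$. By \eqref{action} the group $\mathbf H$ attached to $F|_K$ preserves $f$ and $g$. The stabilizer $\Gamma$ of $\La$ in $\mathbf H(\Q)$ is arithmetic, and Theorem B applies by Lemma \ref{conj}. Consider the real set
\[
\mathcal X=\{x\in V_\R: f(x)=0,\ g(x)\geq0\}.
\]
It lies within a bounded distance of $K_\R$. So every limit of $x/|x|$, as $x\to\infty$ in $\mathcal X$, is a null unit vector $u\in K_\R$. By scaling in a hyperbolic plane, elements of $\mathbf H(\R)$ make such a vector arbitrarily short. Since $\mathbf H(\R)=C\,\Gamma$, some $\ga\in\Gamma$ satisfies $|\ga u|<1$. The set of null unit vectors in $K_\R$ is compact. We obtain a finite set $\Sigma\subset\Gamma$ and an integer $R$ such that
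\begin{equation}\label{descent}
\text{for every } x\in\mathcal X \text{ with } |x|>R \text{ there is a } \ga\in\Sigma \text{ with } |\ga x|<|x|.
\end{equation}
Now run through all integers $R$ and all finite sets $\Sigma$ of rational linear maps preserving $f$, $g$ and $\La$, and test \eqref{descent} for each. The search terminates. A point of least norm among those of $X^+$ with a given value of $g$ then satisfies $|x|\leq R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
Suppose first that $K=\Q e$ is a null line, with $\ell(e)=1$. Put $L=\partial_ef$, which is nonconstant by \eqref{nonzero}. Write $x=we+z$ with $z$ in a fixed complement of $K$. Then $L(x)=L(z)$, and on $X^+$ we have
\[
wL(z)+f(z)=0,\qquad w\geq\Phi(z).
\]
For large $z$ this gives $w\gg|z|^2$, so that $|L(z)|=|f(z)|/w\ll1$. For the remaining $z$ the same bound is trivial. Thus $L$ takes finitely many values on $X^+$.

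If $K$ is a split plane, choose a null basis $e_1,e_2$ so that $f(x)=y_1y_2+f(z)$ for $x=y_1e_1+y_2e_2+z$ with $z\in K^\perp$. On $X^+$ we have $|z|^2\ll1+|y_1|+|y_2|$ by \eqref{ell}. Hence $|y_1y_2|\ll1+|y_1|+|y_2|$, and $\min(|y_1|,|y_2|)$ is bounded. The level sets of $y_1$ and $y_2$ are parallel to $e_2^\perp$ and $e_1^\perp$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moving}]
We begin with the unipotent type. Choose a nonzero $e\in\rad(F|_K)$, with $\ell(e)=0$ if possible. Again $L=\partial_ef$ is nonconstant. For $v\in K$ and $t\in\Q$ consider the Eichler transformation
\[
\tau_t(x)=x+tL(x)\,v-\bigl(t\,\partial_vf(x)+t^2F(v)L(x)\bigr)\,e.
\]
It maps $\La$ into itself whenever $t$ is a sufficiently divisible integer. Since $F(e)=F(e,v)=0$, we have
\[
f(x+av+be)=f(x)+a\,\partial_vf(x)+a^2F(v)+bL(x),
\]
and so $f\circ\tau_t=f$. By \eqref{ell} it follows that $g(\tau_tx)-g(x)=\ell(\tau_tx-x)$.

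If $\ell(e)=0$, choose $v$ with $\ell(v)=1$. Then $g\circ\tau_t-g=tL$, and (1) follows on taking $t=j!$ with $j$ large. For (2), either $X$ lies in the hyperplane $L=0$, or $g$ is unbounded above on $X$. Theorem A decides which.

Otherwise $\rad(F|_K)=\Q e$, and we may take $\ell(e)=1$. The form $F$ is nondegenerate on the nonzero space $K_0=\ker\ell$, and for $v\in K_0$ we have
\[
g\circ\tau_t-g=-t\,\partial_vf-t^2F(v)L.
\]
Taking $F(v)\neq0$ and $t=j!$ gives (1). If $F(v)L(x)<0$ for some $v\in K_0$ and $x\in X$, which we can decide by Theorem A, then $g$ is unbounded above on $X$. Suppose that this is not so. Move the origin so that the linear part of $f$ vanishes on $K_0$. Write $x=we+y+z$, with $y\in K_0$ and $z$ in a complement of $\Q e$ in $K_0^\perp$. Then $L(x)=L(z)$, and on $X^+$
\[
wL(z)+F(y)+f(z)=0,\qquad F(y)L(z)\geq0,\qquad w\geq\Phi(z).
\]
Multiplying the equation by $L(z)$ gives $wL(z)^2\leq|L(z)f(z)|$. As in the proof of Proposition \ref{cusp}, $L$ is bounded on $X^+$. This proves (2).

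\medskip

We turn to the hyperbolic type. Apply Lemma \ref{pell} to $K$, and extend $\delta$ to $\ga\in GL(V)$. The eigenvalues of $\ga$ are units, so \eqref{powers} holds. For $\sigma\neq\mathrm{id}$ the powers of $\delta^\sigma$ are bounded, by Lemma \ref{conj}. Thus \eqref{delta} and \eqref{action} give, uniformly for $j\geq0$,
\begin{equation}\label{growth}
g(\ga^jx)-g(x)=\eps^j\,\frac{F(x,u')}{F(u,u')}\,\ell(u)+O(|x|).
\end{equation}
The null vectors span $K_\R$, so we can arrange that $\ell(u)\neq0$. Then the maps $\ga^{j!}$, with $j$ large, satisfy (1).

For (2), let $x_K$ be the orthogonal projection of $x$ onto $K$, and put $\varphi(x)=\ell(x_K)$. This is a nonzero $\Q$-linear map from $V$ to $E$. Suppose that $\varphi(x)>0$ for some $x\in X$. Writing $x_K$ in a null basis of a hyperbolic plane in $K_\R$, we find null vectors with $F(x,u')F(u,u')\ell(u)>0$. By Lemma \ref{pell} and \eqref{growth}, $g$ is unbounded above on $X$.

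Suppose instead that $\varphi\leq0$ on $X$. On $X^+$ we then have
\[
\Phi(x-x_K)\leq\varphi(x)\leq0,
\]
so both $x-x_K$ and $\varphi(x)$ are bounded. The other conjugates of $\varphi(x)$ are linear functions of $x-x_K$, so they are bounded too. Hence $\varphi$ takes finitely many values on $X^+$. Its level sets are proper rational affine subspaces.

It remains to decide which of these two cases holds. If $\la$ is rational, use Theorem A. If not, then $F$ has rank at least four, and $\varphi$ factors through $V/\rad F$. When the linear part of $f$ is nonzero on $\rad F$, the image of $X$ in $V/\rad F$ is empty or contains a coset. So $\varphi$ is positive somewhere on $X$ unless $X$ is empty. Otherwise a translation by a vector of $V_1^\perp$, which does not alter $\varphi$, brings $f$ to the form $F-c$. Lemma \ref{sign} now applies on $V/\rad F$.
\end{proof}

\section{The values on a quadric}

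Semidefinite pencils arise through the following classical fact, whose short proof we recall.

\begin{thmC}[Finsler \cite{Fi}]
Let $F$ and $G$ be real quadratic forms, with $F$ indefinite. If $G\leq0$ on the null cone of $F$, then $\la F-G$ is positive semidefinite for some real $\la$.
\end{thmC}

Indeed, let $F(x)=1$ and $F(y)=-1$. On the line $x+ty$ the form $G+G(y)F$ is an affine function of $t$. It is nonpositive at the two zeros of $F$, which lie on opposite sides of $t=0$. Hence $G(x)\leq-G(y)$, and we may take $\la=\sup\{G(x):F(x)=1\}$. For rational forms the admissible $\la$ form a semialgebraic set defined over $\Q$, so we can compute an algebraic one.

\begin{proof}[Proof of Theorem \ref{values}]
We prove the statement for cosets, by induction on $\dim V$. The case $V=0$ is trivial, and by Theorem A we may assume that $X\neq\emptyset$. The induction hypothesis finishes the proof whenever we can find finitely many rational hyperplanes such that every value of $g$ on $X^+$ is taken at a point of $X$ on one of them.

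\medskip
\noindent\textit{Step 1.} Suppose that $\partial_ef$ vanishes identically for some $e\neq0$. Scale $e$ so that $\La+e=\La$. Then $X+e=X$. If $G(e)>0$, then $g$ is unbounded above on $X$. The same holds if $G(e)=0$ and $\partial_eg$ is nonzero somewhere on $X$. If $G(e)=0$ and $\partial_eg$ vanishes on $X$, choose a rational linear form $\mu$ with $\mu(e)=1$. Every value of $g$ on $X$ is then taken at a point with $0\leq\mu(x)<1$, and we are done.

If $G(e)<0$, let $U$ be the orthogonal complement of $e$ with respect to $G$. For $z\in U$ we have $f(te+z)=f(z)$ and $g(te+z)=a(t)+b(z)$, where $a(t)\to-\infty$ as $|t|\to\infty$. We may assume that $t$ and $z$ range independently over cosets. Let $m$ be the maximum of $a$, and apply the induction hypothesis to $f$ and $b+m$ on $U$. Either $g$ is unbounded above, or only finitely many known values of $a$ and of $b$ can have a nonnegative sum.

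\medskip
\noindent\textit{Step 2.} We may now assume that there is no such $e$. The linear part of $f$ is then injective on $\rad F$, so $\dim\rad F\leq1$.

Suppose that $\rad F=0$, and move the origin so that $f=F-c$. If $F$ is definite, or $V$ is a split plane, or $X=\{0\}$, then $X$ lies in finitely many computable hyperplanes. Otherwise put $U=V$ and go to Step 3.

Suppose that $\rad F=\Q e$, with $\partial_ef=-1$. If $U$ is a complement of $\Q e$, then $f(z+we)=f(z)-w$ for $z\in U$. The projection of $X$ to $U$ is a finite union of cosets, and on $X$
\[
g=g(z)+f(z)\,\partial_eg(z)+G(e)f(z)^2.
\]
Let $G(e)\geq0$. If the right side has degree three or four, its leading form takes a positive value, so it is unbounded above on every coset. If it has degree at most two, we apply the induction hypothesis on $U$, with the zero polynomial in place of $f$.

Let $G(e)<0$, and take $U$ orthogonal to $e$ with respect to $G$. On $X^+$ we have $w^2\ll1+|z|^2$, and hence $|F(z)|\ll1+|z|$. If $F|_U$ is definite, then $z$ is bounded. If $U$ is a split plane, then the smaller coordinate of $z$ in a null basis is bounded. In both cases we are done. Otherwise go to Step 3.

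\medskip
\noindent\textit{Step 3.} In the remaining cases $\rad F\cap\rad G=0$. The space $U$ is nondegenerate, indefinite and not a split plane, and $X$ contains a point $x$ which is not the critical point of $f$ on $x+U$.

Suppose that $G$ is positive at a real null vector $u_0$. We may take $u_0\in U_\R$, since removing the component along $e$ does not decrease $G$. Restrict to $x+U$ and place the origin at the critical point, so that $0\neq x\in U$. There is a null vector $u_0'\in U_\R$ with $F(u_0,u_0')F(x,u_0')\neq0$. Indeed, a general null vector will do if $\dim U\geq3$, and if $\dim U=2$ we use the fact that $x$ is not null. Lemma \ref{pell} now gives an isometry $\delta$ with $G(u)>0$ and $F(x,u')\neq0$. By \eqref{delta} and \eqref{powers}, $g$ tends to $+\infty$ along the points $\delta^{j!}x\in X$.

If there is no such $u_0$, Theorem C places us in the setting of Section 4. Propositions \ref{bounded}, \ref{cusp} and \ref{moving}(2) complete the induction.
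\end{proof}

\section{The circle method}

In this section $r$ is $1$ or $2$, and $F_1,\ldots,F_r$ are integral quadratic forms in $n$ variables. We assume that every nontrivial rational combination of them has rank at least $\rho$, where $\rho=5$ if $r=1$ and $\rho=13$ if $r=2$. We need a version of Birch's theorem in which the terms of lower degree vary.

\begin{prop}\label{circle}
Let $\f^{(j)}$ be a sequence of systems of $r$ integral polynomials with quadratic parts $F_1,\ldots,F_r$, and let $P_j\to\infty$. Assume the following, with convergence taken coefficientwise.
\begin{enumerate}
\item The systems $P_j^{-2}\f^{(j)}(P_jx)$ converge to a real system $\f_\infty$ which has a nonsingular real zero.
\item For each prime $p$, the systems $\f^{(j)}$ converge $p$-adically to a system $\f_p$ which has a zero in $\Z_p^n$.
\end{enumerate}
Then $\f^{(j)}$ has a zero in $\Z^n$ for all large $j$.
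\end{prop}

We first supply the nonsingular local zeros. Let $r=2$. Over any field of characteristic zero, every nontrivial combination of $F_1$ and $F_2$ has rank at least $7$. This is clear if the ratio of the coefficients is rational or transcendental. Otherwise the combination and one of its conjugates have equal rank and span the pencil. It follows that the cone
\[
Z=\{x: F_1(x,\cdot) \text{ and } F_2(x,\cdot) \text{ are linearly dependent}\},
\]
which is the union of the radicals of these combinations, has codimension at least $6$.

\begin{lemma}\label{padic}
A system over $\Z_p$ with quadratic parts $F_1,\ldots,F_r$ which has a zero in $\Z_p^n$ also has a nonsingular one.
\end{lemma}

\begin{proof}
We may assume that the origin is a singular zero. Recall that a form of rank at least five over $\Q_p$ has a nonsingular zero. This settles the case $r=1$.

Let $r=2$, and suppose that the linear parts are not both zero. After a change of basis over $\Q_p$ the system is $(F',G'+\mu)$, where $F',G'$ are forms and $\mu\neq0$ is linear. As $F'$ has rank at least five on $\ker\mu$, the system $(F',\mu)$ has a nonsingular zero $v$. For small $t\neq0$ the implicit function theorem gives a nonsingular zero $v_t$ of $(F',\mu+tG')$ near $v$. Then $tv_t$ is the required zero.

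If both linear parts vanish, we need a common zero of $F_1$ and $F_2$ outside $Z$. Restrict to a general subspace of dimension $13$. There $F_1=0$ is a smooth projective quadric of dimension $11$, and $Z$ has projective dimension at most $6$. The quadric contains a $\mathbb P^4$ defined over $\Q_p$. It is homogeneous under $SO(F_1)$, whose $\Q_p$-points are Zariski dense. Since $4+6<11$, some translate of this $\mathbb P^4$ defined over $\Q_p$ misses $Z$. The form $F_2$ has a zero on the translate, and we scale it into $\Z_p^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{circle}]
Fix a unit cube $\mathcal B$ with a nonsingular zero of $\f_\infty$ in its interior. Write $P=P_j$ and
\[
S(\alpha)=\sum_{x\in\Z^n\cap P\mathcal B}\exp\bigl(2\pi i\,\alpha\cdot\f^{(j)}(x)\bigr).
\]
Let $\M(Q)$ be the set of $\alpha\in(\R/\Z)^r$ for which $\max_i\|q\alpha_i\|\leq QP^{-2}$ for some positive integer $q\leq Q$. Here $\|\cdot\|$ is the distance to the nearest integer. Put $\kappa=\rho/(2r)$, so that $\kappa>r+1$. For every $\eta>0$ and $1\leq Q\leq P^r$ we have
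\begin{equation}\label{weyl}
S(\alpha)\ll P^{n+\eta}Q^{-\kappa}\qquad(\alpha\notin\M(Q)),
\end{equation}
uniformly in the terms of lower degree, which may even be real.

This is Birch's estimate as refined in \cite{Di} and \cite{Schi}; we recall the argument. For $1\leq T\leq P$ let $\mathcal A_T$ be the set of integer vectors $|y|\leq T$ with $\|2\sum_i\alpha_iF_i(y,e_k)\|\leq TP^{-2}$ for all standard basis vectors $e_k$. Weyl differencing removes the lower terms and, with Davenport's shrinking lemma, gives $|S(\alpha)|^2\ll P^{2n+\eta}T^{-n}|\mathcal A_T|$; see \cite[Lemmas 2.1--2.4]{Bi}. Take $T=cQ^{1/r}$ with $c$ small, the case $T<1$ being trivial. If the integer vectors $(2F_i(y,e_k))_{i\leq r}$ with $y\in\mathcal A_T$ span $\Q^r$, then Cramer's rule shows that $\alpha\in\M(Q)$. Otherwise $\mathcal A_T$ lies in the radical of a nontrivial rational combination, so $|\mathcal A_T|\ll T^{n-\rho}$. This gives \eqref{weyl}.

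The set $\M(Q)$ has measure $O(Q^{r+1}P^{-2r})$, and by Dirichlet's theorem it is the whole torus when $Q=P^{2r/(r+1)}$. Summing \eqref{weyl} over dyadic $Q$, we see that the integral of $|S|$ outside $\M(P^{1/10})$ is $o(P^{n-2r})$.

On $\M(P^{1/10})$ write $\alpha=a/q+\beta P^{-2}$, with $\gcd(a_1,\ldots,a_r,q)=1$. The gradient of $\f^{(j)}$ is $O(P)$ on $P\mathcal B$ by (1). Splitting the sum into residue classes modulo $q$ therefore gives
\begin{equation}\label{major}
S(\alpha)=P^nA_j(a,q)I_j(\beta)+O\bigl(q(1+|\beta|)P^{n-1}\bigr),
\end{equation}
where
\begin{align*}
A_j(a,q)&=q^{-n}\sum_{x\bmod q}\exp\bigl(2\pi i\,a\cdot\f^{(j)}(x)/q\bigr),\\
I_j(\beta)&=\int_{\mathcal B}\exp\bigl(2\pi i\,P^{-2}\beta\cdot\f^{(j)}(Px)\bigr)\,dx.
\end{align*}
The error term contributes $o(P^{n-2r})$ to the integral. Uniformly in $j$ we have
\[
A_j(a,q)\ll q^{-\kappa+\eta},\qquad I_j(\beta)\ll(1+|\beta|)^{-\kappa+\eta}.
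\]
The first bound is \eqref{weyl} for a cube of side $q$, with $Q=q/2$. For the second, rescale the polynomials in $I_j$ to a cube of side $|\beta|^{10}$, and compare \eqref{weyl} for $Q=|\beta|/2$ with \eqref{major} for $q=1$.

For fixed $q$ the systems $\f^{(j)}$ are eventually constant modulo $q$, by (2). As $\kappa>r+1$, dominated convergence shows that
\[
P_j^{2r-n}\,\#\{x\in\Z^n\cap P_j\mathcal B:\f^{(j)}(x)=0\}\longrightarrow\sigma_\infty\prod_p\sigma_p.
\]
Here $\sigma_\infty$ and $\sigma_p$ are the usual densities of zeros of $\f_\infty$ in $\mathcal B$ and of $\f_p$ in $\Z_p^n$, and the product converges absolutely. Each factor is positive, because there is a nonsingular zero at each place by (1) and Lemma \ref{padic}.
\end{proof}

We draw one consequence for each value of $r$. The first is classical.

\begin{cor}\label{five}
Let $h$ be an integral polynomial of degree two in five variables whose quadratic part $H$ is nondegenerate and not negative definite. Put $\mathcal S=h(\Z^5)$. There is a modulus $M$ such that $\mathcal S$ contains every element of $\mathcal S+M\Z$ if $H$ is indefinite, and every sufficiently large element if $H$ is positive definite.
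\end{cor}

\begin{proof}
If not, there are integers $m_j\in(\mathcal S+j!\,\Z)\setminus\mathcal S$, with $m_j\geq j$ in the definite case. Pass to a subsequence which converges in every $\Z_p$. By compactness the limit is a value of $h$ on $\Z_p^5$. Apply Proposition \ref{circle} to $h-m_j$. In the definite case take $P_j=m_j^{1/2}$, so that $\f_\infty=H-1$. In the indefinite case take $P_j=j+|m_j|$, so that $\f_\infty=H$. We find that $m_j\in\mathcal S$ for large $j$, a contradiction.
\end{proof}

\begin{cor}\label{hasse}
Suppose that $\rad F\cap\rad G=0$ and that every nontrivial rational combination of $F$ and $G$ has rank at least $13$. Assume either that no nontrivial real combination is semidefinite, or that $(f,g,\la)$ is of unipotent or hyperbolic type for some $\la$. If \eqref{sys} is soluble modulo every integer, then it is soluble in $\Z^n$.
\end{cor}

\begin{proof}
In the first case $F$ is indefinite, and $G$ takes both signs on its null cone by Theorem C. The smooth real points of the projective quadric $F=0$ form a connected manifold, dense in the real quadric. Removing $Z$, which has codimension at least five in it, leaves it connected and dense. So $F=G=0$ has a real solution outside $Z$; compare \cite{SD}. Now apply Proposition \ref{circle} to the constant sequence $(f,g)$.

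In the second case take $\ga_j$ and $P_j$ from Proposition \ref{moving}(1), with $\La=\Z^n$, and put $\f^{(j)}=(f,g\circ\ga_j)$. These integral systems have quadratic parts $F,G$ and converge to $(f,g)$ at every prime. Along a subsequence their real limit is
\[
\f_\infty=(F,\,G+\mu)
\]
for a nonzero real linear form $\mu$. Since $F$ is indefinite of rank at least $13$ and $K_\R$ is a proper subspace, there is a real null vector $u$ with $F(u,\cdot)\neq0$, $\mu(u)\neq0$ and $u\notin K_\R$. Then $G(u)=-(\la F-G)(u)<0$. The point $-\mu(u)u/G(u)$ is a zero of $\f_\infty$. There the gradient of $F$ is nonzero and annihilates $u$, while the derivative of $G+\mu$ along $u$ is $-\mu(u)\neq0$. So this zero is nonsingular. Proposition \ref{circle} gives an integer zero $x$ of some $\f^{(j)}$, and $\ga_jx$ solves \eqref{sys}.
\end{proof}

\section{The algorithm}

We first remove the inessential variables.

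\begin{lemma}\label{radical}
Let $0\neq e\in\rad F\cap\rad G$. Either $f$ and $g$ both descend to $V/\Q e$, or one can decide whether $f=g=0$ has a solution in $\La$.
\end{lemma}

\begin{proof}
Scale $e$ so that $\La+e=\La$. The derivatives $\partial_ef$ and $\partial_eg$ are constant. If they are not both zero, we may replace $f,g$ by rational combinations with $\partial_ef=0$ and $\partial_eg=1$. There is then a solution if and only if some $x\in\La$ satisfies $f(x)=0$ and $g(x)\in\Z$. The last condition is a congruence, so Theorem A applies.
\end{proof}

Repeated use of the lemma either decides \eqref{sys} or reduces it to a pair with $n=N(f,g)$, without changing the ranks of the combinations of $F$ and $G$. Hence Corollary \ref{reduce} follows from Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\rad F\cap\rad G=0$. A solution, if there is one, is found by enumeration. So it suffices to give a procedure which halts exactly when there is none, and to run the two in parallel. By examining the minors of $aF+bG$ we can decide whether some nontrivial rational combination has rank at most $12$.

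\medskip
\noindent\textit{Case 1: there is no such combination.} Test whether some nontrivial real combination is semidefinite. If so, after exchanging $f,g$ and changing signs, we can compute an algebraic $\la$ with $\la F-G$ positive semidefinite, and determine the type. In the cases covered by Corollary \ref{hasse} we search for a modulus to which \eqref{sys} is insoluble. In the bounded type we check whether $0\in g(X^+)$, using Proposition \ref{bounded}.

In the cuspidal type we restrict to each hyperplane of Proposition \ref{cusp} in turn. On its direction space $e^\perp$ the vector $e$ lies in the radical of both $F$ and $G$. By Lemma \ref{radical} we either decide solubility on the hyperplane or pass to the quotient by $\Q e$. Since $K\cap e^\perp=\Q e$, the form $\la F-G$ is positive definite on this quotient. The equation $\la f-g=0$ then leaves finitely many points to check.

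\medskip
\noindent\textit{Case 2: there is such a combination.} Now $n\geq31$, and we may assume that $F$ itself has rank at most $12$. The space
\[
Y=\{v\in V:\partial_vf\equiv0\}\subset\rad F
\]
has codimension at most $13$ in $V$. As $Y\cap\rad G=0$, the map $v\mapsto G(v,\cdot)$ embeds the radical of $G|_Y$ in the dual of $V/Y$. Hence $G|_Y$ has rank at least $n-26\geq5$. Choose a subspace $W\subset Y$ of dimension five on which $G$ is nondegenerate, and let $U$ be its orthogonal complement with respect to $G$. For $y\in W$ and $z\in U$ we have
\[
f(y+z)=f(z),\qquad g(y+z)=g_0(z)-h(y).
\]
Split $\Z^n$ into finitely many sums of cosets in $W$ and $U$, and treat each separately. After choosing coordinates and multiplying the equations by nonzero integers, we may assume that $y$ and $z$ are integer vectors, that all coefficients are integers, and that $h$ satisfies the hypotheses of Corollary \ref{five}. We must decide whether
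\begin{equation}\label{final}
f(z)=0,\qquad g_0(z)\in\mathcal S
\end{equation}
has a solution.

For $M=1,2,\ldots$ list the residue classes of $z$ modulo $M$ on which $g_0(z)\in\mathcal S+M\Z$. This is a finite computation, and every solution of \eqref{final} lies in a listed class. If $H$ is indefinite, halt if $f$ has no zero in any listed class. This is decided by Theorem A. If $H$ is positive definite, apply Theorem \ref{values} to $f$ and $g_0-\min\mathcal S$ on each listed class. Halt if $g_0$ is bounded above on the zeros of $f$ in every such class, and none of the resulting values of $g_0$ belongs to $\mathcal S$. Membership in $\mathcal S$ is decided by a finite search.

If the procedure halts, then \eqref{final} has no solution. Conversely, if \eqref{final} has no solution, it halts at the latest at the modulus of Corollary \ref{five}. This proves Theorem \ref{main}.
\end{proof}

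\section{Further remarks}

Removing the hypothesis on $N(f,g)$ would require much more. A pair of forms has a nontrivial rational zero exactly when it has an integer zero in one of the nonzero residue classes modulo $2$. An algorithm for all pairs in four variables would therefore decide which intersections of two quadrics in $\mathbb P^3$ have a rational point. These include curves of genus one, and we know of no unconditional algorithm for them.

The number $31$ arises as $2\cdot13+5$, and the ranks $13$ and $5$ enter only through Section 6. A version of that section for smaller ranks would lower it, as Sections 3 to 5 hold in every dimension. Since the algorithm relies on searches which are only known to terminate, we obtain no estimate for its running time or for the least solution.

\end{document}
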